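# Unitary Expanders of Linear Size and Exponentially Small Error Based on Linear Codes and Random Interleavers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Random quantum circuits built from linear codes, random interleavers and one layer of $T$ gates are constructed and analyzed. It is shown that $O(n)$ Clifford+$T$ gates on $n$ qubits, in depth $O(\log n)$ and without ancillas, reproduce the Haar average to within $2^{-n}$ in every representation of the projective unitary group. The best earlier bounds were $O(n^2)$ gates and depth $O(n)$. More generally, error $2^{-\ell}$ with $1\le\ell\le n$ is reached with $O(n)$ gates, of which $O(\ell)$ are $T$ gates, in depth $O(\log 2\ell)$. The first two bounds are proved to be of optimal order, and so is the third when $\ell\ge\log^2 n$. As a consequence, unitary $t$-designs with relative error $\epsilon$ are obtained from $O(nt+\log(1/\epsilon))$ gates for every $t$. The analysis rests on two facts. An interleaved linear code fools all linear tests on matrices, and three finite groups suffice to imitate the Haar measure because they are nearly independent in pairs.

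## I. Introduction

In quantum information theory, Haar-random unitaries play the part that random codes play in Shannon theory. Since they require exponentially many gates, they are replaced in practice by a distribution $\nu$ on small circuits. A demanding measure of the quality of $\nu$ is its *essential norm* $\lambda(\nu)$, the largest distance between the $\nu$-average and the Haar average over all representations. A distribution with $\lambda(\nu)$ bounded away from $1$ is called a unitary expander. For many uses, however, $\lambda(\nu)$ must be exponentially small. For instance, the standard way to obtain a unitary $t$-design on $n$ qubits asks for $\lambda(\nu)\le\epsilon4^{-nt}$ [2].

Much is known about constant essential norm. Bourgain and Gamburd [3] proved a spectral gap in each fixed dimension. Chen *et al.* [4] obtained gaps for random circuits that are nearly independent of the order of the moment. Baer and Haah [5] recently proved that two brickwork layers have a constant gap in all representations, and Anshu *et al.* [6] obtained the same with depth-one Clifford circuits and a $T$ gate. By repetition, these results give $\lambda\le2^{-\ell}$ with $O(n\ell)$ gates in depth $O(\ell)$. At $\ell=n$, this leaves the gate count undetermined between $n$ and $n^2$.

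Designs have also been constructed by other routes [7]–[11], with gate counts that exceed $nt$ by logarithmic factors. For example, Cleve *et al.* [7] use $O(n\log n\log\log n)$ gates for $t=2$. Liu and Helsen [11] reach depth $O(\log(n/\epsilon)+t\log t)$ on a line for $t=O(n)$, with $O(nt\log t)$ non-Clifford gates. In this paper, we determine the order of the gate count needed for every essential norm between $2^{-n}$ and $1/2$, and we deduce that $O(nt)$ gates suffice for designs.

The method comes from the work of Yang, Chen and Qiu [1] on joint source-channel coding. They observed that a linear code with a good spectrum, once randomly interleaved, can stand in for a uniformly random matrix. They also observed that pairwise independence is all that the analysis needs, and that the nonlinear part of an encoder can be a separate final stage. We carry each of these three points over to quantum circuits.

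Section II introduces biases of random matrices and angles between groups. It shows that an interleaved code of linear size has exponentially small bias.

Section III contains the main result. Section III-B reduces the problem to pairwise conditions on finite groups, and Section III-C implements these groups by interleaved codes.

Section IV gives the lower bounds and the application to designs. The proofs are collected in Section V, and Section VI compares the results with earlier ones and lists what remains open.

In what follows, logarithms are binary, $\|\cdot\|$ is the operator or Euclidean norm, and all implied constants are absolute. Random objects are independent unless stated otherwise.

## II. Linear Codes, Biases, and Angles

A *network* is a directed acyclic graph with in-degrees and out-degrees at most two. Some sources are marked as inputs, and some sinks, distinct from the inputs, are marked as outputs. Each non-input node carries the sum modulo 2 of its predecessors. An entry of the matrix computed by a network is the parity of a number of paths. Reversing all edges therefore computes the transposed matrix.

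We use the codes of Spielman [12], with fan-out bounded as in [13] and with messages padded by zeros when necessary.

**Proposition 2.1 ([12], [13]).** *There are an integer $c_0\ge1$ and a number $\delta>0$ with the following property. For every $k$, one can construct in polynomial time a matrix $E\in\mathbb F_2^{N\times k}$, with $k\le N\le c_0k$, such that $Ex$ has weight at least $\delta N$ for all $x\ne0$. Moreover, $E$ is computed by a network with at most $c_0k$ nodes and depth $O(\log 2k)$.*

For binary matrices of the same shape, put $\langle C,A\rangle=\sum_{i,j}C_{ij}A_{ij}$. The *bias* [16] of a random matrix $A$ is
$$\max_{C\ne0}\bigl|\mathbb E(-1)^{\langle C,A\rangle}\bigr|.$$
Let $\Sigma$ be a uniformly random $N\times N$ permutation matrix, the *interleaver*. Let $\Delta$ be a diagonal matrix with uniformly random entries in $\mathbb F_2$.

**Proposition 2.2.** *Let $E_1$ and $E_2$ consist of the first $k_1$ and $k_2$ columns of $E$. The random matrix*
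$$A=E_1^{\mathsf T}\,\Delta\,\Sigma\,E_2\tag{1}$$
*has bias at most $e^{-\delta^2N/4}$. Each realization is computed by a network with at most $2c_0k$ nodes and depth $O(\log2k)$.*

**Remark 2.1.** Over $\mathbb F_2$, a good joint spectrum in the sense of [1] means that the interleaved code maps each nonzero vector to a uniform vector. Equivalently, the tests $C$ of *rank one* have zero bias. We tolerate an exponentially small bias, but we need it for tests of *every rank*.

Placing local randomness between a code and its transpose is an idea of Ishai *et al.* [14] and of Druk and Ishai [15], who treat rank one. For higher ranks the interleaver is indispensable. If $\Sigma$ were fixed, $A$ would lie in a space of dimension at most $N$, and its bias would be $1$ whenever $k_1k_2>N$.

The next proposition removes ancillas by the familiar device of borrowed bits [17].

**Proposition 2.3.** *Let $A$ be computed by a network with $s$ nodes and depth $D$. Then the map $(x,y,w)\mapsto(x,y+Ax,w)$, where $w$ consists of $s$ bits with arbitrary values, has a CNOT circuit of size $O(s)$ and depth $O(D+1)$.*

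Now let $\rho$ be a finite-dimensional unitary representation of a group. For a subgroup $\mathcal G$, let $\Pi_{\mathcal G}$ be the orthogonal projection onto the vectors fixed by $\mathcal G$. If $\mathcal G$ is finite, $\Pi_{\mathcal G}$ is the average of $\rho$ over $\mathcal G$. As in [18]–[20], the angle between two subgroups is measured by
$$\cos(\mathcal G,\mathcal G')=\|\Pi_{\mathcal G}\Pi_{\mathcal G'}-\Pi_{\langle\mathcal G,\mathcal G'\rangle}\|.$$

**Proposition 2.4.** *Let $g$ be a random element of a finite abelian group $\mathcal G$. If $|\mathbb E\chi(g)|\le\beta$ for every nontrivial character $\chi$, then $\|\mathbb E\rho(g)-\Pi_{\mathcal G}\|\le\beta$.*

**Proposition 2.5.** *Let a finite group $\mathcal G$ normalize a finite abelian group $\mathcal V$. Suppose that $\mathcal V$ is generated by the $\mathcal G$-conjugates of a subgroup $\mathcal Y\subseteq\mathcal V$. Then*
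$$\cos(\mathcal Y,\mathcal G)^2\le\max_{\chi\ne1}\ \Pr\{\chi\text{ is trivial on }g\mathcal Yg^{-1}\},$$
*where $\chi$ ranges over the nontrivial characters of $\mathcal V$ and $g$ is uniform on $\mathcal G$.*

Proposition 2.4 follows by diagonalizing $\rho$ on $\mathcal G$. Propositions 2.2, 2.3 and 2.5 are proved in Section V-A.

## III. Unitary Expanders Based on Linear Codes and Random Interleavers

### A. Formulation of the Problem

Let $d=2^n$ and $\omega=e^{i\pi/4}$. A *Clifford+$T$ circuit* uses the Hadamard gate $H$, the gates $T=\mathrm{diag}(1,\omega)$ and $S=T^2$, and CNOT gates between arbitrary pairs of qubits. No ancillas or measurements are allowed.

From now on, $\rho$ is a continuous finite-dimensional unitary representation of $\mathrm U(d)$ that is trivial on scalars. The main example is $U\mapsto U^{\otimes t}\otimes\bar U^{\otimes t}$. Write $\Pi_*=\Pi_{\mathrm U(d)}$ for the Haar average of $\rho$. The essential norm of a distribution $\nu$ is
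$$\lambda(\nu)=\sup_\rho\ \|\mathbb E_{U\sim\nu}\,\rho(U)-\Pi_*\|.$$
Since $\rho(U)\Pi_*=\Pi_*\rho(U)=\Pi_*$, the product of $r$ independent samples satisfies
$$\lambda(\nu^{*r})\le\lambda(\nu)^r.\tag{2}$$
The problem is to reach $\lambda(\nu)\le2^{-\ell}$ with the least size, depth and number of $T$ gates. These costs are always taken in the worst case over the support of $\nu$.

### B. Essential Properties for the Construction

We first show that a condition on pairs is enough. For orthogonal projections $P$ and $P'$, let $P\wedge P'$ project onto the intersection of their ranges.

**Lemma 3.1.** *Let $(P_a)$ be orthogonal projections on a finite-dimensional space, indexed by the vertices of a finite bipartite graph with sides $I,J$ and maximum degree at most two. Suppose that nonadjacent projections commute, and that adjacent ones satisfy*
$$\|P_aP_b-P_a\wedge P_b\|\le\eta\le\tfrac14.$$
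*Put $P_I=\prod_{a\in I}P_a$ and $P_J=\prod_{b\in J}P_b$. Then*
$$\Bigl\|P_IP_J-\bigwedge_aP_a\Bigr\|\le3\eta.$$

**Remark 3.1.** It is well known that pairwise angle bounds give a spectral gap, both for spin chains [21] and for groups [18]–[20]. We need the stronger conclusion that a single pass has error $O(\eta)$, regardless of the number of projections.

We apply the lemma twice. Let $\mathcal L\cong\mathrm{GL}_n(\mathbb F_2)$ be the group of unitaries $|x\rangle\mapsto|gx\rangle$, which is the group generated by CNOT gates. With subscripts denoting qubits, define
$$\mathcal Y=\langle T_1,\dots,T_m\rangle,\qquad\mathcal W=\langle(HTH)_{m+1},\dots,(HTH)_{2m}\rangle.$$

**Theorem 3.1.** *If $50\le m\le n/2$, then for every $\rho$,*
$$\|\Pi_{\mathcal Y}\Pi_{\mathcal W}\Pi_{\mathcal L}-\Pi_*\|\le3\,(15/16)^{m/2}.$$

**Remark 3.2.** A random linear map followed by one symbolwise nonlinear stage is thus exponentially close to Haar measure. This is the layout of the encoder in [1], with $T$ gates in place of the quantizer. Random Clifford circuits with added single-qubit gates were studied in [26], [5] and [6], among others. The new feature is that *one* layer gives an error exponentially small in $m$, in all representations at once. The proof uses none of the earlier gap theorems.

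A typical element of $\mathcal L$ needs about $n^2/\log n$ gates, so $\mathcal L$ must itself be replaced. Suppose $n\ge4m$ and put $K=2\lfloor n/(2m)\rfloor$. Then $K\ge4$ and $m\le n/K\le2m$. Split the qubits into $K$ registers $x_1,\dots,x_K$, each of size between $m$ and $2m$, with indices taken modulo $K$.

Let $\mathcal X_i\subseteq\mathcal L$ be the abelian group of all maps
$$x_i\leftarrow x_i+Ax_{i+1},\tag{3}$$
where $A$ is an arbitrary binary matrix of the right shape. Let $\mathcal X_{\rm o}$ and $\mathcal X_{\rm e}$ be the direct products of the $\mathcal X_i$ over odd and even $i$, respectively. Such cyclic arrangements of elementary subgroups go back to Ershov and Jaikin-Zapirain [19].

**Lemma 3.2.** *If $4\le m\le n/4$, then for every $\rho$,*
$$\|\Pi_{\mathcal X_{\rm o}}\Pi_{\mathcal X_{\rm e}}-\Pi_{\mathcal L}\|\le3\cdot2^{-m/2}.$$

### C. Circuits Based on Linear Codes and Random Interleavers

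The groups $\mathcal X_i$ are abelian, so by Proposition 2.4 a matrix of small bias can replace the uniform matrix in (3). Put $\kappa=4c_0+4$, and let $50\le m\le n/\kappa$. Take the code of Proposition 2.1 with $k=2m$. The distribution $\nu_{n,m}$ is defined by three steps.

1. For every even $i$, apply (3) with a fresh matrix $A$ drawn as in (1).
2. Do the same for every odd $i$.
3. Apply $T^{r_j}$ to qubit $j$ for $j\le m$, and $HT^{r_j}H$ to qubit $j$ for $m<j\le2m$. Each $r_j$ is uniform on $\{0,\dots,7\}$.

**Lemma 3.3.** *Every sample of $\nu_{n,m}$ has a Clifford+$T$ circuit of size $O(n)$ and depth $O(\log m)$, with at most $2m$ gates $T$, all in one layer. Moreover,*
$$\lambda(\nu_{n,m})\le2e^{-\delta^2m/2}+3\cdot2^{-m/2}+3\,(15/16)^{m/2}.\tag{4}$$

Choosing $m$ and repeating the circuit gives the main result.

**Theorem 3.2.** *There is a constant $n_0$ with the following property. For all $n\ge n_0$ and $\ell\ge1$, there is a distribution $\nu$ on ancilla-free $n$-qubit Clifford+$T$ circuits with*
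$$\lambda(\nu)\le2^{-\ell}.$$
*It can be sampled in time polynomial in $n$ and $\ell$. Every circuit in its support has*

- *$O(n+\ell)$ gates;*
- *$O(\ell)$ gates $T$, arranged in $O(\lceil\ell/n\rceil)$ layers;*
- *depth $O\bigl(\lceil\ell/n\rceil\log(2\min\{\ell,n\})\bigr)$.*

In particular, until it reaches $2^{-n}$, the error falls doubly exponentially with the depth, while the size stays $O(n)$. The proofs for this section are in Section V-B.

## IV. Further Discussions

### A. The Necessary Cost of a Small Essential Norm

The following bounds use standard tools: light cones, and the fourth moment of Pauli coefficients that underlies stabilizer entropy [25].

**Theorem 4.1.** *Let $n$ be sufficiently large and $1\le\ell\le n$. Let $\nu$ be a distribution on ancilla-free circuits of one- and two-qubit gates with $\lambda(\nu)\le2^{-\ell}$. Then:*

1. *some circuit has at least $n/8$ gates;*
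2. *some circuit has depth at least $\log\ell-\log\log(4n)$;*
3. *if the circuits are Clifford+$T$, some circuit has at least $\ell-1$ gates $T$.*

Hence, for $1\le\ell\le n$, the optimal size is $\Theta(n)$ and the optimal number of $T$ gates is $\Theta(\ell)$. For $\log^2n\le\ell\le n$, the optimal depth is $\Theta(\log\ell)$. Theorem 3.2 attains all three simultaneously.

### B. Unitary Designs of Arbitrary Order

Let $\Phi_\nu(X)=\mathbb E_{U\sim\nu}U^{\otimes t}X(U^\dagger)^{\otimes t}$, and let $\Phi_*$ be the same map for Haar measure. The distribution $\nu$ is a *$t$-design with relative error $\epsilon$* if both $\Phi_\nu-(1-\epsilon)\Phi_*$ and $(1+\epsilon)\Phi_*-\Phi_\nu$ are completely positive. By [2, Lemma 4], this holds whenever $\lambda(\nu)\le\epsilon4^{-nt}$. Taking $\ell=2nt+\log(1/\epsilon)$ in Theorem 3.2 proves the next result.

**Corollary 4.1.** *For all $n\ge n_0$, $t\ge1$ and $0<\epsilon<1$, there is an efficiently samplable $t$-design with relative error $\epsilon$ whose circuits are ancilla-free and have $O(nt+\log(1/\epsilon))$ Clifford+$T$ gates.*

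The depth can be lowered by the gluing method of Schuster, Haferkamp and Huang [8].

**Corollary 4.2.** *If also $2^{-nt}\le\epsilon\le1/2$, the circuits can be chosen with $O(nt)$ gates, $O(t)$ layers of $T$ gates, and depth $O(t\log\log(nt/\epsilon))$.*

**Remark 4.1.** For $t\le2^{n/2}$ and $\epsilon\ge2^{-nt}$, the gate count is within a factor $O(\log n)$ of the usual counting bound [2]. Indeed, the averaged state $\Phi_\nu(|0\rangle\langle0|^{\otimes t})$ must have rank $\binom{d+t-1}{t}\ge2^{nt/2}$. There are at most $(n+1)^{2s}$ Clifford+$T$ circuits with at most $s$ gates. Therefore $s\ge nt/(4\log(n+1))$.

The proofs of Theorem 4.1 and Corollary 4.2 are in Section V-C.

## V. Proofs

### A. Proofs of Results in Section II

*Proof of Proposition 2.2.* Fix $C\ne0$ and put $\hat C=E_1CE_2^{\mathsf T}$. The matrix $E_1C$ has a column that is a nonzero codeword, so it has at least $\delta N$ nonzero rows. Each of them is encoded by $E_2$ into a row of $\hat C$ of weight at least $\delta N$.

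Let $\sigma$ be the permutation with $\Sigma_{a,\sigma(a)}=1$. Then
$$\langle C,A\rangle=\langle\hat C,\Delta\Sigma\rangle=\sum_a\Delta_{aa}\hat C_{a,\sigma(a)}.$$
Averaging over $\Delta$ gives
$$\mathbb E(-1)^{\langle C,A\rangle}=\Pr\{\hat C_{a,\sigma(a)}=0\text{ for all }a\}.$$

Choose $\lceil\delta N/2\rceil$ nonzero rows of $\hat C$, and reveal $\sigma$ on them one at a time. Before each step, fewer than $\delta N/2$ columns have been used. The current row therefore has at least $\delta N/2$ ones in unused columns, and $\sigma$ selects one of them with conditional probability at least $\delta/2$. The probability above is thus at most
$$(1-\delta/2)^{\delta N/2}\le e^{-\delta^2N/4}.$$

To compute $A$, take the network of $E$ and a reversed copy of it. Whenever $\Delta_{aa}=1$, join output $\sigma(a)$ of the first to input $a$ of the second. Keep only the first $k_2$ inputs and the first $k_1$ outputs marked. ∎

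*Proof of Proposition 2.3.* Identify the input nodes with the bits of $x$, and assign a bit of $w$ to every other node. The level of a node is the length of the longest path ending in it. Let $\Gamma$ be the CNOT circuit that goes through the levels in order and adds to each node its predecessors. The edges entering one level form a bipartite graph of degree at most two, so each level takes at most two layers.

The circuit $\Gamma$ is linear and does not change $x$. When $w=0$, it evaluates the network. Its output nodes therefore hold $Ax+Bw$ for some matrix $B$. Apply $\Gamma$, add the output nodes to $y$, and apply $\Gamma^{-1}$. This adds $Ax+Bw$ to $y$ and restores $w$.

Now repeat these three steps with all gates controlled by $x$ deleted from $\Gamma$. This adds $Bw$ to $y$, leaving $y+Ax$. ∎

*Proof of Proposition 2.5.* The projection $\Pi_{\mathcal V}$ commutes with $\rho(\mathcal G)$, and $\langle\mathcal Y,\mathcal G\rangle=\mathcal V\mathcal G$. Hence $\Pi_{\langle\mathcal Y,\mathcal G\rangle}=\Pi_{\mathcal V}\Pi_{\mathcal G}$, and
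$$\begin{aligned}\cos(\mathcal Y,\mathcal G)^2&\overset{(a)}=\|\Pi_{\mathcal G}(\Pi_{\mathcal Y}-\Pi_{\mathcal V})\Pi_{\mathcal G}\|\\&\overset{(b)}=\|\Pi_{\mathcal G}\,\mathbb E_g[\Pi_{g\mathcal Yg^{-1}}-\Pi_{\mathcal V}]\,\Pi_{\mathcal G}\|\\&\le\|\mathbb E_g[\Pi_{g\mathcal Yg^{-1}}-\Pi_{\mathcal V}]\|.\end{aligned}$$
Here (a) holds because $\Pi_{\mathcal Y}-\Pi_{\mathcal V}$ is an orthogonal projection, and (b) holds because $\Pi_{\mathcal G}$ absorbs $\rho(g)$.

Decompose the space according to the characters of $\mathcal V$. The last operator vanishes on the trivial component. On the component of $\chi\ne1$, it is the scalar $\Pr\{\chi\text{ is trivial on }g\mathcal Yg^{-1}\}$. ∎

### B. Proofs of Results in Section III

*Proof of Lemma 3.1.* Put $Q_a=1-P_a$. We first show that, for adjacent $a$ and $b$,
$$Q_aQ_b+Q_bQ_a\ge-\eta(Q_a+Q_b),\tag{5}$$
$$\|Q_bQ_a\phi\|\le\eta\|Q_a\phi\|\quad\text{whenever }Q_b\phi=0.\tag{6}$$

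By Jordan's lemma, the space is an orthogonal sum of subspaces of dimension one or two that are irreducible under $P_a$ and $P_b$. In dimension one the projections commute, and both claims are clear. In dimension two, $P_a$ and $P_b$ project onto lines whose angle has cosine $\gamma\le\eta$, and the same is true of $Q_a$ and $Q_b$. This gives (6). Also, $Q_a+Q_b$ has eigenvalues $1\pm\gamma$. Thus $(Q_a+Q_b)^2\ge(1-\eta)(Q_a+Q_b)$, which is (5).

On the common range of all the $P_a$, the operator in the lemma is zero. Restrict to the orthogonal complement, which is invariant under every $P_a$. There the operator $\Lambda=\sum_aQ_a$ is positive definite. Products of commuting projections are nonnegative, so (5) and the degree bound give $\Lambda^2\ge(1-2\eta)\Lambda$. It follows that $\Lambda\ge1/2$.

Put $\Lambda_I=\sum_{a\in I}Q_a$, and consider $M=P_J\Lambda_IP_J=P_J\Lambda P_J$ as an operator on the range of $P_J$. Then $M\ge1/2$. For $\phi$ in that range,
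$$\begin{aligned}\|P_IM\phi\|^2&\overset{(a)}\le\|(1-P_J)\Lambda_I\phi\|^2\\&\overset{(b)}\le\sum_{b\in J}\Bigl\|\sum_{a\sim b}Q_bQ_a\phi\Bigr\|^2\\&\overset{(c)}\le4\eta^2\sum_{a\in I}\|Q_a\phi\|^2\\&=4\eta^2\langle\phi,M\phi\rangle\le8\eta^2\|M\phi\|^2.\end{aligned}$$
Step (a) uses $P_I\Lambda_I=0$, which gives $P_IM\phi=-P_I(1-P_J)\Lambda_I\phi$. Step (b) uses $1-P_J\le\sum_{b\in J}Q_b$, together with $Q_bQ_a\phi=Q_aQ_b\phi=0$ for nonadjacent $a,b$. Step (c) uses (6) and the degree bound on both sides of the graph.

Since $M$ maps the range of $P_J$ onto itself, $\|P_IP_J\|\le\sqrt8\,\eta\le3\eta$ on the complement. ∎

*Proof of Theorem 3.1.* For $a\in\mathbb F_2^n$, define $T_a|x\rangle=\omega^{[a\cdot x]}|x\rangle$, where $[a\cdot x]\in\{0,1\}$ is regarded as an integer. These operators generate a finite abelian group $\mathcal V$. Conjugation by $g\in\mathcal L$ sends $T_a$ to $T_{g^{-\mathsf T}a}$. Hence $\mathcal L$ normalizes $\mathcal V$, and the conjugates of $\mathcal Y$ generate $\mathcal V$.

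We use the known cubic nature of these phases (see [22]). Take $a,b_1,\dots,b_4\in\mathbb F_2^n$, and write $b_R=\sum_{i\in R}b_i$ for $R\subseteq\{1,2,3,4\}$. Since $[z]=(1-(-1)^z)/2$,
$$\sum_R(-1)^{|R|}[(a+b_R)\cdot x]=-\frac{(-1)^{a\cdot x}}2\prod_{i=1}^4\bigl(1-(-1)^{b_i\cdot x}\bigr)\in\{0,\pm8\}.$$
As $\omega^8=1$, we obtain
$$\prod_RT_{a+b_R}^{(-1)^{|R|}}=1.\tag{7}$$

Let $\chi$ be a nontrivial character of $\mathcal V$, and put $Z_\chi=\{a:\chi(T_a)\ne1\}$. This set is nonempty, so fix $a\in Z_\chi$. By (7), for every choice of the $b_i$, at least one of the 15 points $a+b_R$ with $R\ne\emptyset$ lies in $Z_\chi$. When the $b_i$ are uniform, each of these points is uniform. Therefore $|Z_\chi|\ge2^n/15$.

For uniform $g\in\mathcal L$, the group $g\mathcal Yg^{-1}$ is generated by $T_{a_1},\dots,T_{a_m}$, where $(a_1,\dots,a_m)$ is a uniform linearly independent tuple. Given its predecessors, $a_j$ is uniform outside a subspace with $2^{j-1}$ elements. It therefore lies in $Z_\chi$ with conditional probability at least
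$$\tfrac1{15}-2^{m-1-n}\ge\tfrac1{16}.$$
Proposition 2.5 now gives
$$\cos(\mathcal Y,\mathcal L)\le(15/16)^{m/2}\le1/4.$$

Conjugation by $H^{\otimes n}$ preserves $\mathcal L$, acting as $g\mapsto g^{-\mathsf T}$. It carries $\mathcal W$ to $\langle T_{m+1},\dots,T_{2m}\rangle$. The same bound thus holds for $\cos(\mathcal W,\mathcal L)$. The groups $\mathcal Y$ and $\mathcal W$ commute, because they act on different qubits. Lemma 3.1 therefore applies with $\Pi_{\mathcal Y},\Pi_{\mathcal W}$ on side $I$ and $\Pi_{\mathcal L}$ on side $J$.

It remains to identify the common fixed space. The group $\mathcal L$ contains all CNOT gates and all permutations of the qubits. The three groups thus generate $T$ and $HTH$ on every qubit, and hence also $S(HSH)S=\omega H$. Up to scalars, the gates $H$, $T$ and CNOT generate a dense subgroup of $\mathrm U(d)$ [23]. By continuity of $\rho$, the common fixed space is the range of $\Pi_*$. ∎

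*Proof of Lemma 3.2.* The groups $\mathcal X_i$ and $\mathcal X_j$ commute unless $j=i\pm1$. For an adjacent pair, apply Proposition 2.5 with $\mathcal G=\mathcal X_{i-1}$ and $\mathcal Y=\mathcal X_i$. Take for $\mathcal V$ the abelian group of maps
$$(B,B'):\quad x_i\leftarrow x_i+Bx_{i+1},\qquad x_{i-1}\leftarrow x_{i-1}+B'x_{i+1}.$$
Conjugation by the element of $\mathcal X_{i-1}$ with matrix $A$ sends $(B,B')$ to $(B,B'+AB)$. The products $AB$ span all matrices of their shape, so the conjugates of $\mathcal X_i$ generate $\mathcal V$.

A nontrivial character of $\mathcal V$ has the form $(-1)^{\langle C,B\rangle+\langle C',B'\rangle}$ with $(C,C')\ne0$. It is trivial on the conjugate $\{(B,AB)\}$ exactly when $A^{\mathsf T}C'=C$. If $C'=0$, this never happens. Otherwise, some column of $A^{\mathsf T}C'$ is a uniform vector of length at least $m$, so it happens with probability at most $2^{-m}$. Hence
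$$\cos(\mathcal X_i,\mathcal X_{i-1})\le2^{-m/2}\le1/4.$$

For distinct qubits $u,v,w$, the commutator of the gates "add $v$ to $u$" and "add $w$ to $v$" is the gate "add $w$ to $u$". Going around the cycle of registers, we obtain every CNOT gate between different registers. One more commutator gives every CNOT gate within a register. The $\mathcal X_i$ therefore generate $\mathcal L$. Since $K$ is even, the cycle is bipartite, and Lemma 3.1 completes the proof. ∎

*Proof of Lemma 3.3.* Let $M_{\rm e}$ and $M_{\rm o}$ be the averages of $\rho$ over steps 1 and 2. A nontrivial character of $\mathcal X_{\rm e}$ is nontrivial on some factor $\mathcal X_i$, and the factors are sampled independently. Since $N\ge2m$, Propositions 2.2 and 2.4 give
$$\|M_{\rm e}-\Pi_{\mathcal X_{\rm e}}\|\le e^{-\delta^2m/2}.$$
The same bound holds for the odd layer.

Step 3 applies a uniform element of $\mathcal Y\times\mathcal W$. The average of $\rho$ under $\nu_{n,m}$ is therefore $\Pi_{\mathcal Y}\Pi_{\mathcal W}M_{\rm o}M_{\rm e}$. All factors are contractions, so (4) follows from Lemma 3.2, Theorem 3.1 and the triangle inequality.

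By Propositions 2.2 and 2.3, each operation (3) takes $O(m)$ gates and depth $O(\log m)$. It involves at most $4m$ register qubits and $4c_0m$ borrowed qubits. Hence $p=\lfloor n/(\kappa m)\rfloor\ge n/(2\kappa m)$ operations of one layer can run in parallel, each borrowing from qubits outside their registers. A layer has at most $n/(2m)$ operations, so $\kappa$ batches suffice. Each operation restores its borrowed qubits, so the batches do not interfere.

Steps 1 and 2 thus have size $O(n)$ and depth $O(\log m)$. In step 3, write $T^r=S^{\lfloor r/2\rfloor}T^{r\bmod2}$. ∎

*Proof of Theorem 3.2.* By (4), there are constants $c>0$ and $m_0\ge50$ such that $\lambda(\nu_{n,m})\le2^{-cm}$ for $m_0\le m\le n/\kappa$. Put $n_0=\kappa m_0$ and
$$m=\min\bigl\{\lfloor n/\kappa\rfloor,\ \max\{m_0,\lceil\ell/c\rceil\}\bigr\},\qquad r=\Bigl\lceil\frac\ell{cm}\Bigr\rceil.$$
By (2), $\nu=\nu_{n,m}^{*r}$ has essential norm at most $2^{-\ell}$.

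We have $m=O(\min\{\ell,n\})$. Moreover, either $r=1$ or $m\ge n/(2\kappa)$. Hence $r=O(\lceil\ell/n\rceil)$ and $mr=O(\ell)$, and the costs follow from Lemma 3.3. Sampling requires only the network of Proposition 2.1, random permutations and random bits. ∎

### C. Proofs of Results in Section IV

*Proof of Theorem 4.1.* The Hermitian Pauli operators are orthonormal for the inner product $\mathrm{tr}(X^\dagger Y)/d$. For a nonidentity Pauli operator $P$, write
$$UPU^\dagger=\sum_{Q\ne1}c_{PQ}(U)\,Q.$$
The coefficients are real, and $\sum_Qc_{PQ}^2=1$. All nonidentity Pauli operators are unitarily conjugate. Under Haar measure, it follows that $\mathbb E\,c_{PQ}=0$ and $\mathbb E\,c_{PQ}^2=1/(d^2-1)$. We use tensor powers of the conjugation representation.

1) Suppose all circuits have at most $s$ gates. Some qubit $j$ is touched with probability at most $2s/n$. For $P=Z_j$, this gives
$$\lambda(\nu)\ge\mathbb E_\nu\,c_{PP}\ge1-4s/n.$$
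Since $\lambda(\nu)\le1/2$, we get $s\ge n/8$.

2) Suppose all circuits have depth at most $D$. Let $\mathcal P$ be the set of nonidentity Pauli operators of weight at most $2^D$, so that $|\mathcal P|\le(4n)^{2^D}$. Put
$$u=Z_1\otimes Z_1,\qquad v=\sum_{Q\in\mathcal P}Q\otimes Q.$$
The operator $UZ_1U^\dagger$ acts on at most $2^D$ qubits. Hence $\langle v,\rho(U)u\rangle=1$ for every circuit, while the Haar average is $|\mathcal P|/(d^2-1)$. Therefore
$$2^{-\ell}\sqrt{|\mathcal P|}\ge1-\frac{|\mathcal P|}{d^2-1}.$$
If the right side is at least $1/2$, then $|\mathcal P|\ge4^{\ell-1}$. Otherwise, $|\mathcal P|\ge4^{n-1}\ge4^{\ell-1}$. In both cases $(4n)^{2^D}\ge\max\{4,4^{\ell-1}\}\ge2^\ell$, which proves the claim.

3) Suppose all circuits have at most $k$ gates $T$. Conjugation by a Clifford gate permutes the Pauli operators up to sign, and conjugation by $T$ at most doubles the number of terms. Thus at most $2^k$ of the $c_{PQ}$ are nonzero for each $P$, and $\sum_Qc_{PQ}^4\ge2^{-k}$. For the unit vector $u=(d^2-1)^{-1/2}\sum_{P\ne1}P^{\otimes4}$, we obtain
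$$\langle u,\rho(U)u\rangle=\frac1{d^2-1}\sum_{P,Q}c_{PQ}^4\ge2^{-k}.$$

By [24, Theorem 5.17], an $L$-Lipschitz function of a Haar unitary, in the Hilbert–Schmidt metric, deviates from its mean by more than $z$ with probability at most $2e^{-\Omega(dz^2/L^2)}$. The function $c_{PQ}=\mathrm{tr}(QUPU^\dagger)/d$ has $L\le2/\sqrt d$. Its fourth moment is therefore $O(d^{-4})$, and $\langle u,\Pi_*u\rangle=O(d^{-2})$. Consequently,
$$2^{-k}\le2^{-\ell}+O(4^{-n})\le2^{1-\ell}$$
for large $n$. ∎

*Proof of Corollary 4.2.* The gluing lemma of [8] provides an absolute constant $c_1\ge1$ with the following property. Let $A,B,C$ be disjoint sets of qubits with $2^{|B|}\ge c_1t^2$. The product of independent $t$-designs on $AB$ and $BC$, with relative errors $\epsilon_1$ and $\epsilon_2$, is a $t$-design on $ABC$ whose relative error $\epsilon_3$ satisfies
$$1+\epsilon_3\le(1+\epsilon_1)(1+\epsilon_2)(1+c_1t^22^{-|B|}).$$

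Put $\xi=\max\{n_0,\lceil\log(4c_1nt^2/\epsilon)\rceil\}$. If $n<2\xi$, Theorem 3.2 with $\ell=3nt$ already gives the claim.

Otherwise, split the qubits into patches with sizes in $[\xi,2\xi]$. Let $U_j$ be a $t$-design on patches $j$ and $j+1$ with relative error $\epsilon/(4n)$. Theorem 3.2 supplies it with $\ell=O(\xi t)$. It thus has $O(\xi t)$ gates, $O(t)$ layers of $T$ gates, and depth $O(t\log\xi)$.

Apply all the odd $U_j$ and then all the even $U_j$. This circuit has the stated costs. It is obtained from $U_1$ by multiplying by $U_2,U_3,\dots$, alternately on the left and on the right. Applying the gluing lemma at each step bounds the relative error by
$$\bigl(1+\epsilon/(4n)\bigr)^{2n}-1\le\epsilon.\qquad∎$$

## VI. Conclusion

We have shown that a random circuit of linear size can be exponentially close to Haar measure in every representation. All of its mixing is done by randomly interleaved linear codes, and its only non-Clifford part is one layer of $T$ gates. The analysis needs only the weights of a product code and the angles between pairs of finite groups. Table I compares the resulting costs with earlier ones.

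**Table I. Cost of essential norm $2^{-\ell}$ on $n$ qubits, for $1\le\ell\le n$**

| Construction | Gates | Depth | $T$ gates |
|---|---|---|---|
| Baer and Haah [5], repeated | $O(n\ell)$ | $O(\ell)$ | (continuous gate set) |
| Anshu *et al.* [6], repeated | $O(n\ell)$ | $O(\ell)$ | $O(\ell)$ |
| Theorem 3.2 | $O(n)$ | $O(\log2\ell)$ | $O(\ell)$ |
| Lower bound, Theorem 4.1 | $n/8$ | $\log\ell-\log\log4n$ | $\ell-1$ |

Our constants are large and have not been optimized. Unlike the circuits of [5], [6] and [11], ours use long-range gates. Three problems remain open.

1. *Size.* For designs of growing order, a factor of up to $\log n$ separates Corollary 4.1 from the counting bound.
2. *Depth.* The optimal depth has been determined here only for $\log^2n\le\ell\le n$.
3. *Wiring.* The interleavers are part of the sampled circuit. We do not know whether the same size can be reached with a wiring fixed in advance.

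## References

[1] S. Yang, Y. Chen, and P. Qiu, "Linear-codes-based lossless joint source-channel coding for multiple-access channels," *IEEE Trans. Inf. Theory*, vol. 55, 2009.

[2] F. G. S. L. Brandão, A. W. Harrow, and M. Horodecki, "Local random quantum circuits are approximate polynomial-designs," *Commun. Math. Phys.*, vol. 346, 2016.

[3] J. Bourgain and A. Gamburd, "A spectral gap theorem in SU(d)," *J. Eur. Math. Soc.*, vol. 14, 2012.

[4] C.-F. Chen, J. Haah, J. Haferkamp, Y. Liu, T. Metger, and X. Tan, "Incompressibility and spectral gaps of random circuits," in *Proc. FOCS*, 2025.

[5] T. Baer and J. Haah, "Random unitary circuits with constant spectral gap," arXiv:2607.20919, 2026.

[6] A. Anshu, S. Balasubramanian, J. Haferkamp, A. W. Harrow, and X. Tan, "Depth-1 expanders on the unitary group and applications," arXiv:2609.01605, 2026.

[7] R. Cleve, D. Leung, L. Liu, and C. Wang, "Near-linear constructions of exact unitary 2-designs," arXiv:1501.04592, 2015.

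[8] T. Schuster, J. Haferkamp, and H.-Y. Huang, "Random unitaries in extremely low depth," *Science*, vol. 389, 2025.

[9] L. Cui, T. Schuster, F. Brandão, and H.-Y. Huang, "Unitary designs in nearly optimal depth," arXiv:2507.06216, 2025.

[10] Z. Du, S. Cheng, and X. Ma, "Low-depth random unitaries without ancillae," arXiv:2609.06528, 2026.

[11] G. Liu and J. Helsen, "(Almost) quadruply optimal unitary designs in 1D," arXiv:2608.18650, 2026.

[12] D. A. Spielman, "Linear-time encodable and decodable error-correcting codes," *IEEE Trans. Inf. Theory*, vol. 42, 1996.

[13] H. J. Hoover, M. M. Klawe, and N. J. Pippenger, "Bounding fan-out in logical networks," *J. ACM*, vol. 31, 1984.

[14] Y. Ishai, E. Kushilevitz, R. Ostrovsky, and A. Sahai, "Cryptography with constant computational overhead," in *Proc. STOC*, 2008.

[15] E. Druk and Y. Ishai, "Linear-time encodable codes meeting the Gilbert–Varshamov bound and their cryptographic applications," in *Proc. ITCS*, 2014.

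[16] J. Naor and M. Naor, "Small-bias probability spaces: Efficient constructions and applications," *SIAM J. Comput.*, vol. 22, 1993.

[17] A. Barenco *et al.*, "Elementary gates for quantum computation," *Phys. Rev. A*, vol. 52, 1995.

[18] J. Dymara and T. Januszkiewicz, "Cohomology of buildings and their automorphism groups," *Invent. Math.*, vol. 150, 2002.

[19] M. Ershov and A. Jaikin-Zapirain, "Property (T) for noncommutative universal lattices," *Invent. Math.*, vol. 179, 2010.

[20] M. Kassabov, "Subspace arrangements and property T," *Groups Geom. Dyn.*, vol. 5, 2011.

[21] M. Fannes, B. Nachtergaele, and R. F. Werner, "Finitely correlated states on quantum spin chains," *Commun. Math. Phys.*, vol. 144, 1992.

[22] M. Amy and M. Mosca, "T-count optimization and Reed–Muller codes," *IEEE Trans. Inf. Theory*, vol. 65, 2019.

[23] P. O. Boykin, T. Mor, M. Pulver, V. Roychowdhury, and F. Vatan, "A new universal and fault-tolerant quantum basis," *Inf. Process. Lett.*, vol. 75, 2000.

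[24] E. S. Meckes, *The Random Matrix Theory of the Classical Compact Groups*. Cambridge University Press, 2019.

[25] L. Leone, S. F. E. Oliviero, and A. Hamma, "Stabilizer Rényi entropy," *Phys. Rev. Lett.*, vol. 128, 2022.

[26] J. Haferkamp, F. Montealegre-Mora, M. Heinrich, J. Eisert, D. Gross, and I. Roth, "Efficient unitary designs with a system-size independent number of non-Clifford gates," *Commun. Math. Phys.*, vol. 397, 2023.
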